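\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tbp}{\textsc{3d-bp}\xspace}
\newcommand{\tsp}{\textsc{3d-sp}\xspace}
\newcommand{\tmvc}{\textsc{3d-mvbb}\xspace}

\title{Three-Dimensional Bin Packing with at Most $2\,\opt+2$ Bins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the packing of axis-aligned cuboids into as few unit cubes as possible (\tbp), and into one box of minimum volume (\tmvc).

Unless $\mathrm{P}=\mathrm{NP}$, no algorithm for \tbp has absolute ratio below $2$. The best known ratios were $6$ (absolute) and about $2.54$ (asymptotic), both due to Kar, Khan, and Rau (ICALP 2025). We give a polynomial-time algorithm that uses at most $2\,\opt+2$ bins, and hence has absolute ratio $4$. We also obtain an asymptotic ratio below $1.941$.

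For \tmvc, where the best known ratio was $3+\eps$, we give a polynomial-time approximation scheme. It works in every fixed dimension and answers a question of the same authors. Our methods also improve the bounds for strip packing, for packing with rotations, and for bin packing in higher dimensions.
\end{abstract}

\section{Introduction}

Loading a container, stacking a pallet, and arranging parts in a 3D printer all call for a compact placement of boxes in space. Problems of this kind go back at least to Gilmore and Gomory~\cite{GG65} and have a large practical literature~\cite{ARCO22}. Much less is known about worst-case guarantees.

The input is a set $I$ of $n$ axis-aligned cuboids, called \emph{items}, which must be translated so that their interiors are disjoint. In 3D Bin Packing (\tbp) we minimize the number of unit cubes (\emph{bins}) that hold them. In 3D Strip Packing (\tsp) we minimize the height of a packing over a unit square. In the Minimum Volume Bounding Box problem (\tmvc) we minimize the volume of one axis-aligned box that holds them. A polynomial-time algorithm has \emph{absolute ratio} $\alpha$ if its cost is at most $\alpha\,\opt$, and \emph{asymptotic ratio} $\alpha$ if its cost is at most $\alpha\,\opt+O(1)$.

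Deciding whether given squares fit into one square is NP-hard~\cite{LTWYC90}. So the absolute ratio of \tbp is at least $2$ unless $\mathrm P=\mathrm{NP}$. An asymptotic approximation scheme is also ruled out, already in the plane~\cite{BCKS06}.

In two dimensions, the absolute ratio $2$ is attained by Harren, Jansen, Pr\"adel, Schwarz, and van Stee~\cite{HJPSS13}. Jansen and Pr\"adel~\cite{JP16} obtained the asymptotic ratio $3/2+\eps$, and Bansal and Khan~\cite{BK14} lowered it to $1.406$. Bansal, Correa, Kenyon, and Sviridenko~\cite{BCKS06} showed that $\opt$ squares of side $1+\eps$ can be filled in polynomial time, and gave a polynomial-time approximation scheme (PTAS) for the smallest bounding rectangle.

In three dimensions, Csirik and van Vliet~\cite{CV93} obtained the asymptotic ratio $T_\infty^3+\eps$, where $T_\infty\approx1.691$ is the harmonic constant, and Caprara~\cite{Cap08} obtained $T_\infty^2+\eps$. For \tsp, Buchwald and Scheithauer~\cite{BS16} gave an absolute ratio of $5$, and Jansen and Pr\"adel~\cite{JP14} an asymptotic ratio of $3/2+\eps$. The work closest to ours is that of Kar, Khan, and Rau~\cite{KKR25}. For \tbp they proved an absolute ratio of $6$, or $5$ with rotations, and an asymptotic ratio of $3T_\infty/2+\eps\approx 2.54$. For \tmvc they proved an absolute ratio of $3+\eps$, gave an asymptotic scheme, and asked whether there is a PTAS. To our knowledge these bounds have not been improved.

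\subsection{Our contribution}

We start with the absolute ratio of \tbp. As in~\cite{KKR25}, large optima are left to an asymptotic algorithm, and items of small total volume are packed by a volume argument. The main task is to make the rest of an optimal packing simple enough to be found. In the plane this is done by rounding long sides to constantly many values and treating thin sides as divisible~\cite{BCKS06,JP16}. In space there are two obstacles.

First, thin items of different orientations interleave, so it is not clear that rounded items can be gathered into constantly many containers. We show that they can, in every dimension, by sampling a grid of points and inflating the items that it hits (Lemma~\ref{lem:sample}). Second, rounding needs room, and an optimal packing may have none. We show that the contents of one bin can be rounded using two bins, even when flat items occur in all three orientations (Proposition~\ref{pro:two}). What remains is a set of thin items of small volume, on which we spend two further bins.

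\begin{theorem}\label{thm:abs}
There is a polynomial-time algorithm for \tbp that uses at most $2\,\opt+2$ bins. In particular, \tbp has a $4$-approximation.
\end{theorem}

If the bins may be enlarged slightly, the second obstacle disappears. The sampling argument then extends the two results of~\cite{BCKS06} mentioned above to all dimensions.

\begin{theorem}\label{thm:mvbb}
Fix a dimension $D$ and $\eps>0$. Any $D$-dimensional cuboids that fit into $k$ unit cubes can be packed in polynomial time into $k$ cubes of side $1+\eps$. The $D$-dimensional Minimum Volume Bounding Box problem admits a PTAS.
\end{theorem}

For the asymptotic ratio, Caprara~\cite{Cap08} rounds all axes but one harmonically and pays $T_\infty$ for each. We use eleven deformations of the unit interval instead. Together they make room for seven rounded copies of every subinterval, so an axis costs $11/7$. Along an axis on which an item is thin, they cost nothing. We combine this with the Round-and-Approx method of Bansal, Caprara, and Sviridenko~\cite{BCS09}, in the form used by Bansal and Khan~\cite{BK14}. The sampled bins favor large items and the rounded bins favor thin ones, and balancing the two gives a ratio below $2$.

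\begin{theorem}\label{thm:asym}
For every $\eps>0$, \tbp has an algorithm with asymptotic ratio $\varrho+\eps$, where
\[
\varrho=2\ln\frac{29}{21}+\frac{1089}{841}<1.941 .
\]
For every fixed $D\ge2$, $D$-dimensional Bin Packing has an algorithm with asymptotic ratio $(11/7)^{D-1}+\eps$.
\end{theorem}

The same tools give a $(3+\eps)$-approximation for \tsp (Theorem~\ref{thm:sp}) and $2\,\opt+1$ bins when rotations are allowed (Theorem~\ref{thm:rot}). Table~\ref{tab} collects the results.

The natural goal for \tbp is an absolute ratio of exactly $2$, and we do not reach it. We use at most $2\,\opt$ bins once $\opt$ exceeds a constant, but below that constant we may use two more.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|c|c|}
\hline
& \multicolumn{2}{c|}{Absolute ratio} & \multicolumn{2}{c|}{Asymptotic ratio}\\
\cline{2-5}
Problem & Previous & This paper & Previous & This paper\\
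\hline
\tbp & $6$ \cite{KKR25} & $4$ & $2.54$ \cite{KKR25} & $1.941$\\
\tbp with rotations & $5$ \cite{KKR25} & $3$ & $2.86$ \cite{Sha21} & $1.941$\\
\tsp & $5$ \cite{BS16} & $3+\eps$ & $3/2+\eps$ \cite{JP14} & --\\
\tmvc & $3+\eps$ \cite{KKR25} & $1+\eps$ & $1+\eps$ \cite{KKR25} & --\\
\hline
\end{tabular}
\caption{Previous and new approximation ratios.}\label{tab}
\end{table}

\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} sets up the tools. Sections~\ref{sec:abs}, \ref{sec:asym}, and~\ref{sec:mvbb} prove Theorems~\ref{thm:abs}, \ref{thm:asym}, and~\ref{thm:mvbb}, respectively. Section~\ref{sec:rot} treats rotations, and Section~\ref{sec:conc} lists open problems. The two structural lemmas are proved in Appendix~\ref{app}.

\subsection{Related work}
In dimension $D>3$ the best previous asymptotic ratio is $T_\infty^{D-1}+\eps$~\cite{Cap08}, which Sharma~\cite{Sha21} extended to rotations. The authors of~\cite{KKR25} expected their method to give $3T_\infty^{D-2}/2$, and Theorem~\ref{thm:asym} is below this value. Asymptotic schemes are known for hypercubes~\cite{BCKS06} and for certain classes of polygons~\cite{DSM26}. Smallest containers were studied by Alt and Scharf~\cite{AS18}, and recently for translates of convex polyhedra by Aamand, Abrahamsen, and Bartlmae~\cite{AAB26}. For 3D Knapsack see~\cite{JKKST25}, and for a survey see~\cite{CKPT17}.

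\section{Preliminaries}\label{sec:prelim}

We work in a fixed dimension $D\ge 2$. For $D=3$ the axes are $x,y,z$. Items have sides in $(0,1]$, $v(\cdot)$ denotes volume, and $a_+=\max(a,0)$. The notation $O(\cdot)$ hides constants that depend only on $D$, while $O_\eps(\cdot)$ may also depend on $\eps$.

\subsection{Items, slots, and templates}

Let $\delta>\mu>0$ be two thresholds. A side of an item is \emph{long} if it is at least $\delta$, and \emph{thin} if it is at most $\mu$. An item with a side in $(\mu,\delta)$ is \emph{medium}, and $J$ denotes the set of all other items. The \emph{shape} of $i\in J$ is the set of axes along which it is long. Its \emph{mass} $m(i)$ is the product of its thin sides, so $\delta^Dm(i)\le v(i)\le m(i)$. An item with no thin side is \emph{large} and has mass $1$. For $D=3$, an item is a \emph{$u$-plate} if it is thin along $u$ only, a \emph{$u$-rod} if it is long along $u$ only, and \emph{tiny} if it has no long side.

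A \emph{slot} is a box together with a shape. Its sides along the axes of the shape are at least $\delta$ and are called long. Its other sides are called thin and may have any positive length. Masses and the names above are defined for slots as for items. A \emph{layout} is a finite set of slots with disjoint interiors in a unit cube. Its total mass is at most $\delta^{-D}$.

An item \emph{fits} a slot if they have the same shape and no long side of the item exceeds the corresponding side of the slot. An \emph{assignment} to a family of layouts consists of numbers $y_{i,s}\ge0$, one for each item $i$ and slot $s$ that it fits, with $\sum_i m(i)y_{i,s}\le m(s)$ for all $s$. The \emph{coverage} of $i$ is $c(i)=\sum_s y_{i,s}$. The \emph{loss at rate $f$} is
\[
\sum_{i}v(i)\,\bigl(f(i)-c(i)\bigr)_+ ,
\]
and the rate is $f\equiv1$ unless stated otherwise. A packing of $J$ is a family of layouts with loss $0$, in which each item is its own slot.

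We use three observations throughout.
\begin{itemize}
\item Cutting a slot along a thin axis changes no coverage.
\item Deleting slots of total volume $V$, or of total mass $V$, raises the loss by at most $V$.
\item Let $\psi$ be nondecreasing with values in $[0,1]$. If the projection $(a,b)$ of each slot on some axis is replaced by a subinterval of $(\psi(a),\psi(b))$, the slots remain disjoint. We call this \emph{deforming} the layout by $\psi$.
\end{itemize}

A \emph{template} is a layout in which every thin side equals a fixed $\theta\le\delta$. It has at most $\theta^{-D}$ slots. We can test whether given slots form a template by trying, for each pair, every separating axis and order. A long side can be lowered to the largest item side not exceeding it without changing which items fit (slots that no item fits are dropped). Hence only $n^{O_\eps(1)}$ templates need to be considered, and they can be listed in polynomial time.

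\medskip\noindent\textbf{Parameters.}
Let $\eps>0$ be a small constant. Given $\delta\le\eps$, put $\lambda=\eps\delta^D$. A quantity is \emph{bounded} if it is at most a function of $D$, $\delta$, and $\lambda$. We choose $\theta$ small enough for all uses of Lemma~\ref{lem:sample} below, and then put $\mu=\eps\theta^D$. Thus $\mu$ is a function of $\delta$ and $\eps$. Starting from $\delta=\eps$ and repeatedly replacing $\delta$ by $\mu$ gives $\lceil D/\eps\rceil$ disjoint ranges $(\mu,\delta)$. An item is medium for at most $D$ of them. We fix a range for which the medium items have volume at most $\eps\,v(I)$.

\subsection{Packing by volume}

The first lemma is standard; see Li and Cheng~\cite{LC90} for $D=3$.

\begin{lemma}\label{lem:vol}
There is a constant $C_D$ such that items of total volume $V$ can be packed in polynomial time
\textup{(i)} into at most $C_D(V+1)$ bins, and
\textup{(ii)} if their sides along an axis $u$ are at most $h$, into a box with side $C_D(V+h)$ along $u$ and side $1$ along the other axes.
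\end{lemma}

\begin{proof}
We use induction on the dimension, the case of dimension $1$ being trivial. For (ii), sort the items by decreasing side along $u$. Cut the list into groups whose cross-sections have total $(D-1)$-volume in $[1,2)$, except that the last group may have less. Each group fits into $3C_{D-1}$ layers as thick as its first item. The thicknesses of the first items sum to at most $h+V$. For (i), cut this packing at integer coordinates and give one more bin to the items met by each cut.
\end{proof}

\begin{lemma}\label{lem:fill}
Given $B$ templates, we can pack items of $J$ into their slots in polynomial time so that the following holds for every assignment to these templates. For each shape, the unpacked items of that shape have volume at most their loss plus $O(\eps)B$. If the large items have loss $0$, they are all packed.
\end{lemma}

\begin{proof}
The shapes can be treated separately. For large items we take a matching of items to slots of maximum volume, which is as good as any fractional matching.

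Consider a shape with $d\ge1$ thin axes, and let $\kappa=\mu/\theta\le\eps$. Multiply the mass of each slot by $1-2D\kappa$. This raises the least possible loss by $O(\eps)B$. Compute an optimal vertex of the linear program that maximizes $\sum_i v(i)c(i)$ over assignments with $c\le1$. Counting tight constraints as in~\cite{LST90}, the items that have positive coverage but are not wholly assigned to one slot are no more numerous than the slots. Their volume is at most $B\theta^{-D}\mu=\eps B$, and we leave them unpacked.

It remains to pack the thin cross-sections of the items assigned to a slot. After scaling, we need that $d$-dimensional boxes with sides at most $\kappa$ and total volume $V\le1-2d\kappa$ fit into a unit cube. This is clear for $d=1$. For $d>1$ we form layers as in~\cite{CGJT80}. Sort the boxes by decreasing height, and cut the list into maximal groups of base volume at most $A=1-2(d-1)\kappa$. Each group fits into one layer by induction, and each group but the last has base volume above $A-\kappa$. So the total height is at most $\kappa+V/(A-\kappa)\le1$.
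\end{proof}

\subsection{Rounding tools}

The next lemma is the linear grouping of Fernandez de la Vega and Lueker~\cite{FL81}. As in~\cite{JP16}, it makes one long axis of every slot free of charge.

\begin{lemma}[Grouping]\label{lem:group}
Consider the slots of one shape in $B$ layouts, and an axis $u$ of that shape. Suppose that their long sides along the other axes take a bounded number of values. Then their sides along $u$ can be shortened to a bounded number of values, raising the loss by at most $\lambda B$.
\end{lemma}

\begin{proof}
Take a class of slots that agree in their other long sides, and let $M$ be its mass. Select at most $1+1/(\lambda\delta^D)$ of its sides along $u$, including the smallest, so that the slots strictly between two consecutive selected values, or above the last one, have mass at most $\lambda\delta^DM$. Round each side down to a selected value. For every $\ell$, the mass of the slots with side at least $\ell$ drops by at most $\lambda\delta^DM$. Reassigning greedily from the longest slots downwards therefore loses at most this much mass. The masses of all classes sum to at most $B\delta^{-D}$.
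\end{proof}

The following two lemmas are the main structural tools. Their proofs are in Appendix~\ref{app}.

\begin{lemma}[Sampling]\label{lem:sample}
Suppose that the long sides in a layout take at most $K$ values, and that $\theta$ is small enough in terms of $D,\delta,\lambda,K$. Then the layout can be replaced by a template that has no new long sides and contains translates of all its large slots, raising the loss by at most $\lambda$.
\end{lemma}

\begin{lemma}[Splitting]\label{lem:split}
Consider finitely many subintervals of $[0,1]$, each of length at least $\delta$, with nonnegative weights of sum at most $2$. Each interval is labeled \emph{fixed} or \emph{free}, and the lengths of the fixed ones take at most $K$ values. Then there are a set $X\subseteq[0,1]$, nondecreasing maps $\psi_1,\psi_2\colon X\to[0,1]$, and a set $\Lambda$ of reals, of size bounded in terms of $\delta,\lambda,K$, with the following properties.
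\begin{enumerate}
\item[\textup{(a)}] $X$ contains finitely many disjoint closed intervals, of total length at least $1-\lambda$, on each of which both maps are affine with slope at least $1$.
\item[\textup{(b)}] Apart from exceptions of total weight at most $\lambda$, every given interval $(a,b)$ has $a,b\in X$ and satisfies the following. If it is fixed, then $\psi_j(b)-\psi_j(a)\ge b-a$ for both $j$. If it is free, then $b-a\le\ell\le\psi_j(b)-\psi_j(a)$ for some $j$ and some $\ell\in\Lambda$; we say that $\psi_j$ \emph{rounds} it to $\ell$.
\end{enumerate}
\end{lemma}

\section{Absolute 4-approximation for 3D-BP}\label{sec:abs}

In this section $D=3$, and we prove Theorem~\ref{thm:abs}. By Theorem~\ref{thm:asym} there is a constant $K_0$ such that we can pack into $2\,\opt$ bins whenever $\opt>K_0$. (The proof of that theorem uses Proposition~\ref{pro:two}, but nothing else from this section.) It remains to prove the following.

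\begin{proposition}\label{pro:small}
If $I$ fits into $k\le K_0$ bins, then a packing into $2k+2$ bins can be computed in polynomial time.
\end{proposition}

\subsection{Two templates for one bin}

\begin{proposition}\label{pro:two}
Suppose that $J'\subseteq J$ fits into one bin. Then there are two templates, each containing a slot for every large item of $J'$, that together cover $J'$ with loss $O(\lambda)$.
\end{proposition}

\begin{proof}
We start from the packing of $J'$, viewed as a layout, and apply Lemma~\ref{lem:split} twice, with volumes as weights. Exceptional slots are deleted. A large slot has volume at least $\delta^3>\lambda$, so it is never exceptional.

\emph{The $x$-axis.} The large slots, of which there are at most $\delta^{-3}$, are fixed. The $y$-plates, $z$-plates, and $x$-rods are free. Cut the slots that are thin along $x$ down to the intervals of Lemma~\ref{lem:split}(a), which deletes volume at most $\lambda$. For $j=1,2$, form a layout $P_j$ by deforming by $\psi_j$ the large slots, all slots thin along $x$, and the free slots that $\psi_j$ rounds. A free slot that both maps round is used only once. Shrink each free slot to its length in $\Lambda$, and every other slot to its former length.

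A free slot has at most one long axis besides $x$. After applying Lemma~\ref{lem:group} along that axis, the long sides of all $y$-plates, $z$-plates, and $x$-rods take a bounded number of values.

\emph{The $y$-axis.} The large slots and $z$-plates of both layouts now have a bounded number of sides along $y$, and we declare them fixed. The other slots that are long along $y$ are the $x$-plates and $y$-rods. Each of them occurs in both layouts, with the same projection on $y$, and we declare it free. Apply Lemma~\ref{lem:split} once to all these projections, counting each free slot once. Deform $P_j$ along $y$ by the new map $\psi_j$, cutting and shrinking as before. Keep each free slot in just one layout, whose map rounds it.

Finally, apply Lemma~\ref{lem:group} along $z$ to the $x$-plates and to the $z$-rods. All long sides now take a bounded number of values, and Lemma~\ref{lem:sample} turns $P_1$ and $P_2$ into templates. Each step has raised the loss by $O(\lambda)$.
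\end{proof}

\subsection{Making room for the remaining items}

The items that are lost have small volume, but they can be plates whose long sides are close to $1$. We therefore need an empty slab in each of the three orientations. One slab will be a new bin. We obtain the other two by spending three templates on one bin of the optimum.

\begin{lemma}\label{lem:point}
Suppose that the slots of a layout that are long along $u$ are divided into fixed and free ones. Assume that the fixed ones have a bounded number of sides along $u$, and that the open projections of the free ones on $u$ have a common point $c$. Then the layout can be deformed along $u$ so that the fixed slots keep their sides and the free slots have a bounded number of sides along $u$, raising the loss by at most $\lambda$.
\end{lemma}

\begin{proof}
Let $\Sigma\subseteq[0,1]$ consist of $0$ and all sums of fixed sides, with repetition, that are at most $1$. Its size is bounded. Put $\beta=\lambda/(2|\Sigma|)$ and $L(p)=p-\max\{\sigma\in\Sigma:\sigma\le p\}$, and define
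\[
\psi(p)=\begin{cases}p-\min(L(p),\beta)&\text{if }p\le c,\\ p+\min(L(1-p),\beta)&\text{if }p>c.\end{cases}
\]
This is a nondecreasing map into $[0,1]$. Outside a set of measure $\lambda$ it is a translation on each of finitely many intervals, and we cut the slots that are thin along $u$ down to these intervals.

A fixed projection $(a,b)$ satisfies $L(b)\le L(a)$ and $L(1-a)\le L(1-b)$. So it is not shortened, whether it lies to the left of $c$, to the right of $c$, or across $c$. A free projection either gains at least $\beta$, and we round its length up to a multiple of $\beta$, or its image has length $1-\sigma-\sigma'$ with $\sigma,\sigma'\in\Sigma$.
\end{proof}

\begin{proposition}\label{pro:three}
Let $0<\eta\le1/4$ and $\delta\le\eta^2/2$, and suppose that $J'\subseteq J$ fits into one bin. Then there are three templates with the following properties. The first leaves a box $\frac\eta2\times1\times1$ empty, the second leaves a box $1\times\frac{\eta^2}2\times1$ empty, and the third has a slot for every large item of $J'$. Up to an additional $O(\lambda)$, they cover $J'$ with loss at most $\eta^2$ on $x$-plates, $\eta^3$ on $y$-plates, $\eta$ on $z$-plates, and $0$ on the other shapes.
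\end{proposition}

\begin{proof}
Distribute the slots of the packing of $J'$ over three layouts, keeping their positions.
\begin{itemize}
\item $P_1$ receives the $y$-plates and $z$-plates that lie in $x\ge\eta$.
\item $P_2$ receives the $x$-plates that lie in $y\ge\eta^2$. It also receives the $y$-plates that lie in $x\le\eta$, after their parts in $y\le\eta^2$ have been cut off.
\item $P_3$ receives the $y$-plates and $z$-plates that cross the plane $x=\eta$, the $x$-plates that cross the plane $y=\eta^2$, and all slots that are not plates.
\end{itemize}
We have dropped the $x$-plates in $y\le\eta^2$, parts of $y$-plates in $[0,\eta]\times[0,\eta^2]\times[0,1]$, and the $z$-plates in $x\le\eta$. This accounts for the stated losses.

In $P_1$, stretch $[\eta,1]$ affinely onto $[\eta/2,1]$ along $x$. Every slot gains at least $\delta^2$, so we can round its side along $x$ up to a multiple of $\delta^2$.

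In $P_2$, stretch $[\eta^2,1]$ onto $[\eta^2/2,1]$ along $y$, and round the $x$-plates along $y$ in the same way. Then multiply all $x$-coordinates by $1+\lambda$ and cut off what lies beyond $x=1$. Only $x$-plates are cut, and the loss grows by at most $\lambda$. The $y$-plates gain at least $\lambda\delta$ along $x$, and we round them up to multiples of $\lambda\delta$. In both $P_1$ and $P_2$, apply Lemma~\ref{lem:group} to the remaining long axis of each shape, and add the empty box as an extra large slot.

In $P_3$, apply Lemma~\ref{lem:group} to the rods. Next apply Lemma~\ref{lem:point} along $x$ with $c=\eta$, the $y$-plates and $z$-plates being free, and apply Lemma~\ref{lem:group} to their other long axis. Now the $z$-plates have a bounded number of sides along $y$. So we can apply Lemma~\ref{lem:point} along $y$ with $c=\eta^2$, the $x$-plates being free, and then Lemma~\ref{lem:group} along $z$.

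Lemma~\ref{lem:sample} turns the three layouts into templates and preserves the two extra slots.
\end{proof}

\noindent\textbf{Overall algorithm.}
Fix $\eta\le\min(1/4,1/(4C_3))$, and then take $\eps$ small enough in terms of $\eta$ and $K_0$. Apply Proposition~\ref{pro:three} to one bin of a packing into $k$ bins, and Proposition~\ref{pro:two} to each of the others. This gives $2k+1$ templates. The algorithm tries all tuples of $2k+1$ templates in which the two empty boxes are reserved, and runs Lemma~\ref{lem:fill} on each.

For the correct tuple all large items are packed. Put each unpacked $u$-plate into a set $U_u$. Put every other unpacked item, including the medium ones, into a set $U_u$ for an axis $u$ along which its side is below $\delta$. Then
\[
v(U_x)\le\eta^2+O(\eps k),\qquad v(U_y)\le\eta^3+O(\eps k),\qquad v(U_z)\le\eta+O(\eps k).
\]
By Lemma~\ref{lem:vol}(ii) and $C_3\eta\le1/4$, the set $U_x$ fits into the box of thickness $\eta/2$, the set $U_y$ fits into the box of thickness $\eta^2/2$, and $U_z$ fits into one new bin. This proves Proposition~\ref{pro:small}. Running it for every $k\le K_0$, together with the asymptotic algorithm, and returning the best packing found proves Theorem~\ref{thm:abs}.\qed

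\begin{theorem}\label{thm:sp}
For every $\eps'>0$, there is a polynomial-time $(3+\eps')$-approximation algorithm for \tsp.
\end{theorem}

\begin{proof}
The optimal height lies between the largest item height and $n$ times that height. So we can guess an upper bound on it that is correct within a factor $1+\eta$, and scale this bound to $1$. Run the algorithm above with $k=1$ and stack the three bins. The set $U_z$ needs only a further height $O(\eta)$. Now take $\eta$ small in terms of $\eps'$.
\end{proof}

\section{Asymptotic 1.941-approximation for 3D-BP}\label{sec:asym}

In this section we prove Theorem~\ref{thm:asym}. We guess $k=\opt$.

\subsection{Rounding with eleven measures}

Let $\gamma=\min(\lambda,\delta/12)$. Choose $\kappa\le\gamma^2\delta$ such that $1/\kappa$ is a bounded multiple of $12$. Write $w^+$ for $w$ rounded up to a multiple of $\kappa$.

\begin{lemma}\label{lem:eleven}
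There are probability measures $\nu_1,\dots,\nu_{11}$ on $[0,1]$ such that
\begin{enumerate}
\item[\textup{(a)}] $\sum_j\lfloor\nu_j(U)/w^+\rfloor\ge7$ for every open interval $U\subseteq[0,1]$ of length $w\ge\delta$, and
\item[\textup{(b)}] $\sum_j\nu_j$ has density at least $11$ outside a set of length $8\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each measure is given by a window $W$ of length $1/q$, with $q\in\{1,2,4\}$, and a point $c$. Let $W'$ be $W$ with a piece of length $\gamma$ removed at each end. The measure has density $q+\gamma^2$ on $W'$. Its remaining mass, which is at least $2q\gamma-\gamma^2$, is an atom at $c$. We use the following measures together with the mirror images of $\mathsf E,\mathsf H,\mathsf Q$ under $p\mapsto1-p$, which have the same multiplicities.
\[
\begin{array}{l|ccccc}
&\mathsf F&\mathsf E&\mathsf H&\mathsf Q&\mathsf M\\\hline
W&[0,1]&[0,1]&[0,\frac12]&[0,\frac14]&[\frac14,\frac34]\\[2pt]
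c&\frac12&2\gamma&\frac14&2\gamma&\frac12\\[2pt]
\text{multiplicity}&1&1&2&1&2
\end{array}
\]
These are eleven measures. Their densities sum to at least $3+4+4$ at every point farther than $\gamma$ from all multiples of $1/4$. This proves (b).

Say that $\nu$ \emph{serves} $U$ $p$ times if $\nu(U)\ge pw^+$. We use three rules.
\begin{enumerate}
\item[(R1)] If $U\subseteq W'$, then $U$ is served $q$ times, since $\nu(U)\ge qw+\gamma^2\delta$. We need this only for $q=1$, where it follows from $\kappa\le\gamma^2\delta$, and we claim it only in that case.
\item[(R2)] If $U\subseteq W$, then $U$ is served $q-1$ times, since $\nu(U)\ge q(w-2\gamma)\ge(q-1)(w+\kappa)$.
\item[(R3)] If $c\in U$ and $p\le4$ is a positive integer with $pw\le q|U\cap W|$, then $U$ is served $p$ times. Indeed, if $U$ contains the interior of $W'$, then $\nu(U)=1$ and $w\le1/p$, so $w^+\le1/p$. Otherwise $U$ misses one of the two end pieces of $W$, and
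\[
\nu(U)\ge q(|U\cap W|-\gamma)+2q\gamma-\gamma^2\ge pw+\gamma/2\ge p(w+\kappa).
\]
\end{enumerate}
Let $U=(a,b)$. All measures are supported in $[\gamma,1-\gamma]$, so we may replace $a$ by $0$ if $a<\gamma$, and $b$ by $1$ if $b>1-\gamma$. By symmetry assume $a\le1-b$. The table shows how often each measure serves $U$. The total accounts for multiplicities.
\[
\begin{array}{l|cccccc|c}
\text{case}&\mathsf F&\mathsf E&\text{mirror of }\mathsf E&\mathsf Q&\mathsf H\,(\times2)&\mathsf M\,(\times2)&\text{total}\\\hline
a=0,\ b\le\frac14&&1&&4&1&&7\\[2pt]
a=0,\ \frac14<b\le\frac12&&1&&2&2&&7\\[2pt]
a=0,\ b>\frac12&1&1&&1&1&1&7\\[2pt]
a\ge\gamma,\ b\le\frac14&1&1&1&3&1&&8\\[2pt]
\gamma\le a<\frac14<b\le\frac12&1&1&1&&2&&7\\[2pt]
\gamma\le a<\frac14,\ b>\frac12&1&1&1&&1&1&7\\[2pt]
a\ge\frac14,\ b\le\frac12&1&1&1&&1&1&7\\[2pt]
a\ge\frac14,\ b>\frac12&1&1&1&&&2&7
\end{array}
\]
In rows 4 to 8, the first three columns follow from (R1). The other entries of rows 4 and 7, and the entry for $\mathsf H$ in row 1, follow from (R2). All remaining entries follow from (R3). In rows 3 and 6 we use that $2|U\cap W|=1-2a\ge b-a$ for $\mathsf H$, and that $2|U\cap W|=\min(2b-\frac12,1)\ge b$ for $\mathsf M$. In row 8 we use that $\frac12\in U\subseteq[\frac14,\frac34]$.
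\end{proof}

\begin{proposition}\label{pro:round}
Suppose that $J$ fits into $k$ bins, and fix an axis $u$. Then there are $11^{D-1}k$ templates, whose long sides lie in one set of bounded size, that cover $J$ with loss $O(\lambda)k$ at rate $7^{s(i)}11^{D-1-s(i)}$. Here $s(i)$ is the number of axes other than $u$ along which $i$ is long.
\end{proposition}

\begin{proof}
For each bin and each way to choose one of the eleven measures for every axis other than $u$, we build a layout. Along an axis with measure $\nu$, replace the projection $U=(a,b)$ of each item by $\bigl(\nu([0,a]),\nu([0,b))\bigr)$, which has length $\nu(U)$. Disjoint intervals remain disjoint. If the item has a long side $w$ along this axis, cut $\lfloor\nu(U)/w^+\rfloor$ pieces of length $w^+$ out of the image.

Summed over all choices of measures, the coverage that an item gets from its own slots is a product with one factor for each axis other than $u$. By Lemma~\ref{lem:eleven}, the factor of a long axis is at least $7$. The factor of a thin axis is at least $11$ times the fraction of the projection that avoids the exceptional set in (b). The exceptional sets define slabs of volume $O(\gamma)$ in each bin, so the loss is $O(\gamma)k$.

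All long sides not parallel to $u$ are now multiples of $\kappa$. Apply Lemma~\ref{lem:group} along $u$ to all layouts together, and then Lemma~\ref{lem:sample} to each of them.
\end{proof}

This already gives the second part of Theorem~\ref{thm:asym}. The set $\Lambda$ of long sides may be assumed to consist of item sides, so it can be guessed. Up to the positions of their slots, there are only $O_\eps(1)$ templates with long sides in $\Lambda$. Divide their multiplicities by $7^{D-1}$ and round up. We obtain $(11/7)^{D-1}k+O_\eps(1)$ templates that cover $J$ at rate $1$ with loss $O(\lambda)k$. The algorithm tries all vectors of multiplicities and applies Lemma~\ref{lem:fill}. By Lemma~\ref{lem:vol}(i), the unpacked and medium items need $O(\eps)k+O_\eps(1)$ more bins.

\subsection{The algorithm for 3D-BP}

Let $D=3$, and take the templates of Proposition~\ref{pro:round} for all three choices of $u$. These $363k$ templates cover large items at rate $3\cdot49=147$, plates at rate $49+2\cdot77=203$, and rods and tiny items at higher rates. Again we guess the set $\Lambda$ of their long sides. Put
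\[
\alpha=\frac{147}{203}=\frac{21}{29},\qquad t=2\ln\frac1\alpha,\qquad
f(i)=\begin{cases}1&\text{if $i$ is large},\\ 1/2&\text{otherwise},\end{cases}\qquad h(i)=e^{-tf(i)} .
\]
Thus $h(i)=\alpha^2$ for large items and $h(i)=\alpha$ for the others. Multiply the multiplicities of the templates by $\alpha/203=\alpha^2/147$ and round up. We get a family $\mathcal R$ of $\frac{1089}{841}k+O_\eps(1)$ templates with long sides in $\Lambda$ that covers $J$ at rate $h$ with loss $O(\lambda)k$. We now sample about $tk$ templates so that $\mathcal R$ suffices for what they leave uncovered.

\medskip\noindent\textbf{Sampling templates.}
Let $\tau$ range over all $n^{O_\eps(1)}$ templates and $s$ over their slots. There is a variable $y_{i,s}$ only if $i$ fits $s$. We solve the following linear program in nonnegative variables:
\begin{align*}
\min\ \textstyle\sum_i v(i)z_i\quad\text{subject to}\quad
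&\textstyle\sum_\tau x_\tau=k,\\
&\textstyle\sum_{s\in\tau}y_{i,s}\le x_\tau&&\text{for all $i$ and $\tau$},\\
&\textstyle\sum_i m(i)y_{i,s}\le m(s)x_\tau&&\text{for all $\tau$ and $s\in\tau$},\\
&z_i+\textstyle\sum_s y_{i,s}\ge f(i)&&\text{for all $i$}.
\end{align*}
Its value is $O(\lambda)k$. To see this, take for each optimal bin the two templates of Proposition~\ref{pro:two}, each with weight $1/2$. The large items occur in both.

Draw $N=\lceil tk\rceil$ templates $\tau_1,\dots,\tau_N$ independently, choosing $\tau$ with probability $x_\tau/k$. The numbers $y_{i,s}/x_\tau$ form an assignment to $\tau$ with coverage $g_\tau(i)=\sum_{s\in\tau}y_{i,s}/x_\tau\le1$. So the sample gives item $i$ coverage at least $1-r_i$, where $r_i=\prod_{j}(1-g_{\tau_j}(i))$. Moreover,
\begin{equation}\label{eq:res}
\E r_i=\Bigl(1-\frac1k\sum_s y_{i,s}\Bigr)^N\le\exp\Bigl(-t\sum_s y_{i,s}\Bigr)\le h(i)+tz_i .
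\end{equation}

\noindent\textbf{Covering the rest.}
The \emph{type} of an item consists of its shape and its long sides rounded up to $\Lambda\cup\{\infty\}$. There are $O_\eps(1)$ types, and items of the same type fit the same slots of $\mathcal R$. For a type $T$ let $Y_T=\sum_{i\in T}m(i)r_i$. Changing one sampled template changes $Y_T$ by at most $2\delta^{-3}$. By the Efron--Stein inequality, a function of $N$ independent variables with differences bounded by $b$ has variance at most $Nb^2/2$. Hence
\[
\Phi=\sum_T(Y_T-\E Y_T)^2
\]
has expectation $O_\eps(k)$. Conditional expectations of $r_i$ and $r_ir_{i'}$ are products over the samples, so those of $\Phi$ can be computed in polynomial time. Fixing the samples one at a time, we find deterministically an outcome with $\Phi=O_\eps(k)$. For this outcome, $\sum_T|Y_T-\E Y_T|=O_\eps(\sqrt k)$.

Let $A_T$ be the mass that the assignment to $\mathcal R$ gives to items of type $T$. Since $m(i)\le\delta^{-3}v(i)$ and $\lambda=\eps\delta^3$, the loss bound for $\mathcal R$ and inequality~\eqref{eq:res} give
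\[
\sum_T\Bigl(\sum_{i\in T}m(i)h(i)-A_T\Bigr)_+=O(\eps)k,\qquad
\sum_T\Bigl(\E Y_T-\sum_{i\in T}m(i)h(i)\Bigr)_+=O(\eps)k .
\]
Therefore $\sum_T(Y_T-A_T)_+=O(\eps)k+O_\eps(1)$. Redistribute the mass $A_T$ within each type in proportion to $m(i)r_i$. Then the sample and $\mathcal R$ together cover $J$ at rate $1$ with loss $O(\eps)k+O_\eps(1)$.

The algorithm tries all vectors of multiplicities for $\mathcal R$ and applies Lemma~\ref{lem:fill} to these templates together with the sample. It packs the unpacked and medium items by Lemma~\ref{lem:vol}(i), and returns the best packing over all guesses. It uses at most
\[
\Bigl(t+\frac{1089}{841}+O(\eps)\Bigr)k+O_\eps(1)=(\varrho+O(\eps))\,\opt+O_\eps(1)
\]
bins. This completes the proof of Theorem~\ref{thm:asym}.\qed

\section{Algorithms for 3D-MVBB}\label{sec:mvbb}

We prove Theorem~\ref{thm:mvbb}, for any fixed $D$.

\subsection{Resource augmentation}

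Suppose that the items fit into $k\le n$ unit cubes. Shrink them by the factor $1+\eps$, and classify the shrunken items as in Section~\ref{sec:prelim}. The original packing provides a slot for each shrunken item of $J$, with room $\eps\delta$ to spare along every long axis. So all long sides of slots can be taken to be multiples of $\eps\delta$.

By Lemma~\ref{lem:sample}, $k$ templates with such long sides cover $J$ with loss at most $\lambda k$, and they have a slot for every large item. There are $O_\eps(1)$ templates of this kind. We try all vectors of multiplicities with sum $k$ and apply Lemma~\ref{lem:fill}.

For the correct vector, the unpacked and medium items have volume $O(\eps)k$, and each has a side below $\delta\le\eps$. In particular each has volume below $\eps$, so they can be divided into $k$ groups of volume $O(\eps)$, one for each cube. Divide each group further according to an axis $u$ along which the item is shorter than $\delta$. By Lemma~\ref{lem:vol}(ii), the part for $u$ fits into a slab of thickness $O(\eps)$ attached to the upper face of the cube along $u$. These $D$ slabs are disjoint. Scaling back gives $k$ cubes of side $1+O(\eps)$.

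\subsection{PTAS}

As in~\cite{AS18,KKR25}, we guess the optimal box. Each of its sides lies between the largest item side along that axis and $n$ times this value. So one of $O_\eps(\log^D n)$ candidate boxes contains the optimal box and exceeds it by a factor of at most $1+\eps$ along each axis. Scale this candidate to the unit cube and use the algorithm above with $k=1$. The resulting box has volume $(1+O(\eps))\opt$. Rescaling $\eps$ proves Theorem~\ref{thm:mvbb}.\qed

\section{3D-BP with rotation}\label{sec:rot}

\begin{theorem}\label{thm:rot}
If items may be rotated by $90^\circ$ about the axes, then \tbp has an algorithm with asymptotic ratio $\varrho+\eps$, and a polynomial-time algorithm that uses at most $2\,\opt+1$ bins.
\end{theorem}

\begin{proof}
Say now that an item fits a slot if some rotation of it does. Mass, and being large or medium, do not depend on the orientation. Lemma~\ref{lem:fill} holds with the number of long sides in place of the shape, because all thin sides of a template are equal. Propositions~\ref{pro:two} and~\ref{pro:round}, applied to the orientations in an optimal packing, give assignments that are valid for the new notion of fitting. Let the type of an item be the multiset of its long sides rounded up to $\Lambda\cup\{\infty\}$. Then Section~\ref{sec:asym} applies without further change and gives the ratio $\varrho+\eps$.

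It remains to treat $k=\opt$ below a constant. Apply Proposition~\ref{pro:two} to all $k$ bins, guess the $2k$ templates, and use Lemma~\ref{lem:fill}. The unpacked and medium items have volume $O(\eps k)$, and each has a side below $\delta$. Turn that side to be vertical. For small $\eps$, Lemma~\ref{lem:vol}(ii) packs all of them into one more bin.
\end{proof}

\section{Conclusion}\label{sec:conc}

We have given a PTAS for \tmvc and brought \tbp to within two bins of the ratio $2$. Whether $2\,\opt$ bins can always be achieved is open. Only instances with bounded optimum remain, and for them our two extra bins serve only to accommodate thin items of arbitrarily small total volume. The first case to settle is $\opt=1$, where we use four bins and NP-hardness forces only two. The absolute ratio of \tsp now lies between $2$ and $3+\eps$.

We do not know whether $11/7$ is the best constant in Lemma~\ref{lem:eleven}. It also remains open whether $D$-dimensional Bin Packing has an asymptotic ratio that is subexponential in $D$.

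\appendix
\section{Structural results}\label{app}

\subsection{Proof of the sampling lemma}

We prove Lemma~\ref{lem:sample}. Let $\lambda'>0$ be small in terms of $D,\delta,\lambda,K$. Let $\Sigma\subseteq[0,1]$ consist of $0$ and all sums of long sides, with repetition, that are at most $1$. Then $|\Sigma|\le(K+1)^{1/\delta}$. Put $\beta=\lambda'/(K+1)^{1/\delta}$. Call a coordinate \emph{safe} if it lies in no interval $[\sigma,\sigma+\beta)$ with $\sigma\in\Sigma$. The unsafe coordinates have measure at most $\lambda'$.

Let $N=\lfloor(1-\lambda')/\theta\rfloor$. On each axis, choose independently one uniform \emph{sample point} in each interval $((j-1)/N,j/N)$, for $j=1,\dots,N$. Consider a slot, and a tuple consisting of one safe sample point in its open projection on each of its thin axes. For every such slot and tuple we create a new slot with the same shape, the same long sides, and thin sides $\theta$. A large slot gives exactly one new slot.

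\medskip\noindent\textbf{The new slots fit into a unit cube.}
Along each axis, \emph{represent} a new slot by the open projection of its parent if the axis is long, and by its sample point if the axis is thin. Any two new slots have disjoint representatives along some axis. If they have different parents, this holds because the parents are disjoint. If they have the same parent, it holds because their tuples differ.

Fix an axis. A \emph{chain} is a set of new slots with pairwise disjoint representatives, and its \emph{length} is the sum of their sides along the axis. Start each new slot at the maximum length of a chain whose representatives are disjoint from its own and lie to the left of it. Slots with disjoint representatives then get disjoint projections. It remains to show that every chain has length at most $1$.

Suppose that a chain consists of intervals of total length $L\le 1$ and of $p\ge1$ points. The intervals to the left of one of these points have total length in $\Sigma$. Since the point is safe, $1-L\ge\beta$. The points lie in at most $1/\delta+1$ gaps of total length $1-L$, so $p\le N(1-L)+2/\delta+2$. Hence
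\[
p\theta\le(1-\lambda')(1-L)+(2/\delta+2)\theta\le1-L
\]
as soon as $\theta\le\lambda'\beta/(2/\delta+2)$.

\medskip\noindent\textbf{Little mass is lost.}
Slots with the same shape and long sides form a class, and there are at most $(K+1)^D$ classes. Consider a class of mass $M$ whose set $T$ of thin axes is nonempty. For $p\in[0,1]^T$ with safe coordinates, let $g(p)$ count the slots of the class whose open projection on $T$ contains $p$. For other $p$, put $g(p)=0$. Then $g\le\delta^{-D}$ and $\int g\ge M-D\lambda'\delta^{-D}$.

The new mass of the class is $(\theta N)^{|T|}\bar g$, where $\bar g$ is the average of $g$ over all tuples of sample points. We have $\E\bar g=\int g$. Two terms of the average are independent unless their tuples share a point, which happens for a fraction at most $D/N$ of the pairs. So the variance of $\bar g$ is at most $D\delta^{-2D}/N$. Also $\theta N\ge1-2\lambda'$ when $\theta\le\lambda'$.

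For small $\theta$, Chebyshev's inequality and a union bound give an outcome in which every class loses mass $O(\lambda'\delta^{-D})$. For small $\lambda'$ these amounts sum to at most $\lambda$. The same items fit all slots of a class, so the loss grows by at most $\lambda$.\qed

\subsection{Proof of the splitting lemma}

We prove Lemma~\ref{lem:split}, assuming $\delta\le1/4$. Suppose first that all fixed lengths are multiples of one grid spacing. Then we could let $\psi_1$ push points away from the nearest grid point and let $\psi_2$ pull them towards it. A fixed interval would have the same offset from the grid at both ends, and a free interval would gain under one of the two maps. In general the fixed lengths are only close to a grid, and we recurse on the errors. This is the iterated Diophantine approximation of Frank and Tardos~\cite{FT87}.

Put $\Gamma=9/\delta$. Choose $\gamma>0$ and an integer $P$ with $(K+1)(36\gamma+4/P)\le\lambda$, and put $\tau=\gamma/(4\Gamma^P)$. In this proof, ``bounded'' refers to $\delta,\lambda,K$.

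\medskip\noindent\textbf{Levels.}
Let $s^0_1,\dots,s^0_K$ be the fixed lengths, and let $s^0_0=1$. Put $r_0=R_0=1$, $Z_0=[0,1]$, and $o_0(p)=p$.

Suppose that level $j-1$ has been defined and that $r_{j-1}=\max_h|s^{j-1}_h|>0$. By Dirichlet's theorem there is a positive integer $M\le\lceil1/\tau\rceil^{K+1}$ such that, with $\rho_j=r_{j-1}/M$, every $s^{j-1}_h$ is within $\tau\rho_j$ of a multiple of $\rho_j$. Let $s^j_h$ be $s^{j-1}_h$ minus that multiple, and let $r_j=\max_h|s^j_h|\le\tau\rho_j$. A residue of largest absolute value becomes zero, and zero residues stay zero. So $r_H=0$ for some $H\le K+1$, and we stop at level $H$.

At level $j$ we also choose $\xi\in[\frac13,\frac23]$ and $R_j=\Gamma^er_j$ with $e\in\{0,\dots,P-1\}$, as described below. Put $t_j=\gamma\rho_j/2$, so that
\begin{equation}\label{eq:scales}
\Gamma R_j\le t_j/2 .
\end{equation}
For $p\in Z_{j-1}$, the \emph{offset} $o_j(p)$ is the number in $[(\xi-1)\rho_j,\xi\rho_j)$ that is congruent to $o_{j-1}(p)$ modulo $\rho_j$. The \emph{pin} of $p$ is $\pi_j(p)=p-o_j(p)$. The point $p$ is \emph{bad} at level $j$ if $o_j(p)$ is within $\gamma\rho_j$ of an end of its range, or if $R_j<|o_j(p)|\le\Gamma R_j$. Otherwise its \emph{sign} $\sigma_j(p)$ is $0$ if $|o_j(p)|\le R_j$, and is the sign of $o_j(p)$ if not. Let $Z_j$ be the set of points with $\sigma_j(p)=0$.

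There are at least $1/(9\gamma)$ candidates for $\xi$ at mutual distance $3\gamma$, and a point is bad in the first way for at most one of them. Once $\xi$ is fixed, a point is bad in the second way for at most one $e$. By averaging, we can choose $\xi$ and $e$ so that the intervals with an end that is bad at level $j$ have weight at most $36\gamma+4/P$. Let $X$ be the set of points that are never bad. The intervals with an end outside $X$ are the exceptions, and their weight is at most $\lambda$.

Since $R_{j-1}/\rho_j\le\Gamma^PM$, the number of pins at each level is bounded. Since $\rho_1=1/M$, the points $0$ and $1$ have offset $0$ at all levels $j\geq 1$, and so lie in $Z_H$.

\medskip\noindent\textbf{The maps.}
On $Z_H$, where $o_H=0$, both maps are the identity. Any other $p\in X$ has a \emph{depth} $j$, the level at which $\sigma=\sigma_j(p)\ne0$. We set
\[
\psi_1(p)=p+t_j\bigl(\sigma+p-\tfrac12\bigr),\qquad
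\psi_2(p)=p-\sigma\min\bigl(|o_j(p)|,t_j\bigr)+\frac{R_j}{\delta}(3\sigma+p).
\]
By~\eqref{eq:scales}, a point of depth $j$ moves by at most $2t_j=\gamma\rho_j$. We have $\rho_{j+1}\le r_j\le R_j$, and the $\rho_j$ decrease. So the points of $X\cap Z_j$ move by at most $R_j$, and their images lie within $2R_j$ of their level-$j$ pins. In particular, all points of $X\cap Z_{j-1}$ move by at most $\gamma\rho_j$.

To check monotonicity, take $p<q$ in $X$. Let $j$ be the first level at which they do not both lie in $Z_j$ with the same pin.
\begin{itemize}
\item Suppose that their level-$j$ pins differ. Then there is a point between them at which the offset wraps around, at distance more than $\gamma\rho_j$ from both. Neither image crosses it.
\item Suppose that they have the same pin $\pi$ and different signs. Under both maps, points of sign $+1$ go to at least $\pi+2R_j$, and points of sign $-1$ go to at most $\pi-2R_j$. Points of sign $0$ go in between.
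\item Suppose that they have the same pin and the same nonzero sign. Then both formulas are nondecreasing in the point.
\end{itemize}
So both maps are nondecreasing. They fix $0$ and $1$, so their values lie in $[0,1]$.

For property (a), consider the points with $|o_1(p)|>t_1$ whose offset is farther than $\gamma\rho_1$ from the ends of its range. They have depth $1$ and form finitely many intervals of total length at least $1-3\gamma$. On each of these, both maps are affine with slope at least $1$. We take slightly smaller closed intervals.

\medskip\noindent\textbf{Fixed intervals.}
Let $a,b\in X$ with $b-a=s^0_h$. We claim that, as long as both ends lie in $Z_{j-1}$, we have $o_j(b)-o_j(a)=s^j_h$ and $\sigma_j(a)=\sigma_j(b)$. By induction, the two sides of the first equation are congruent modulo $\rho_j$. They are equal because $|s^j_h|\le\gamma\rho_j$ and $a$ is not bad. The signs agree because $|s^j_h|\le R_j$, whereas offsets of different signs differ by more than $(\Gamma-1)R_j$.

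So either both ends lie in $Z_H$ and do not move, or they have the same depth $j$ and the same sign. In the latter case $\psi_1$ lengthens the interval by $t_j(b-a)$, and $\psi_2$ lengthens it by at least $(R_j/\delta)(b-a)-|s^j_h|\ge0$.

\medskip\noindent\textbf{Free intervals.}
Let $\Lambda$ consist of the following numbers, for $j=1,\dots,H$:
\begin{itemize}
\item the multiples of $\delta t_j$ within $3R_{j-1}$ of a difference of two level-$(j-1)$ pins;
\item the numbers $\Delta-8R_j/\delta$, where $\Delta$ is a difference of two level-$j$ pins.
\end{itemize}
The size of $\Lambda$ is bounded because $R_{j-1}/t_j$ is bounded.

Let $(a,b)$ be free, with $a,b\in X$. If both ends lie in $Z_H$, then $b-a$ is a difference of level-$H$ pins. It belongs to $\Lambda$ since $R_H=0$, and both maps round the interval.

Otherwise, let $j$ be the first level at which some end has a nonzero sign. Then $b-a$ is within $2R_{j-1}$ of a difference of level-$(j-1)$ pins. So any map that lengthens the interval by at least $\delta t_j$ rounds it.

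Suppose that $\sigma_j(a)\le\sigma_j(b)$. If the signs are equal, $\psi_1$ lengthens the interval by $t_j(b-a)\ge\delta t_j$. If they differ, it lengthens it by at least $t_j/2-R_j\ge\delta t_j$.

Finally, suppose that $\sigma_j(a)>\sigma_j(b)$. Let $A=o_j(a)$ if $\sigma_j(a)=1$, and $A=0$ otherwise. Let $B=-o_j(b)$ if $\sigma_j(b)=-1$, and $B=0$ otherwise. Then $A+B>\Gamma R_j$. With $\Delta=\pi_j(b)-\pi_j(a)$ we have
\[
b-a\le\Delta-A-B+R_j,\qquad
\psi_2(b)-\psi_2(a)\ge\Delta-(A-t_j)_+-(B-t_j)_+-8R_j/\delta .
\]
If $\max(A,B)\ge t_j$, then $\psi_2$ lengthens the interval by at least $t_j-\Gamma R_j\ge\delta t_j$. Otherwise
\[
b-a\le\Delta-8R_j/\delta\le\psi_2(b)-\psi_2(a),
\]
and the middle term belongs to $\Lambda$. In both cases $\psi_2$ rounds the interval, which proves (b).\qed

\end{document}
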